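\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hil}{X^{[n]}}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\length}{length}

\title[Constant scalar curvature on Hilbert schemes of points]
{Constant scalar curvature K\"ahler metrics on the Hilbert schemes of points in the projective plane}
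\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all large $n$, every K\"ahler class on the Hilbert scheme $\hil$ of points in $X=\PP^2$ contains a metric of constant scalar curvature. We extend this across flips of $\hil$, and show that every log Fano pair formed by $\hil$ and a multiple of its divisor of non-reduced subschemes is K-polystable.
\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $\hil$ of $n$ points in $X=\PP^2$ is a rational manifold of dimension $2n$ and Picard number two. Li, Qin and Zhang \cite{LQZ} determined its K\"ahler cone and constructed its first flip, and its whole minimal model program is now understood \cite{ABCH,LZ}. Once the K\"ahler cone is known, one can pose Calabi's problem: which of its classes contain a constant scalar curvature K\"ahler (cscK) metric? By the work of Chen and Cheng \cite{CC}, Chi Li \cite{Li1}, Boucksom and Jonsson \cite{BJ3}, and Darvas and Zhang \cite{DZ}, this is a question about K-stability. In this paper, we shall prove that for large $n$ the answer is all of them, and that the same holds after the first flip.

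The closest earlier results are perturbative. The variety $\hil$ is a crepant resolution of the K\"ahler--Einstein orbifold $\Sym^n(X)$. The openness theorem of Boucksom, Jonsson and Trusiani \cite{BJT} treats classes on such a resolution which are sufficiently close to the pulled-back class, with no control on the distance. Denisova and Dervan \cite{DD} give an explicit range of classes when the singular Fano variety is uniformly K-stable. They raise the problems of finding the exact range and of allowing continuous automorphisms. Their criterion does not apply to $\Sym^n(X)$, on which $G=\mathrm{PGL}_3$ acts.

Let $H$ be the divisor of subschemes meeting a fixed line, and $B$ the divisor of non-reduced subschemes. Then $K_{\hil}=-3H$, and by \cite{LQZ} the class
\begin{equation}\label{L}
L=H-mB/2
\end{equation}
is ample exactly when $0<m<1/(n-1)$. By a \emph{flipped model} we mean a smooth projective variety $Y$ obtained from $\hil$ by a finite, possibly empty, sequence of $K$-flips. We keep the names $H$, $B$ and $L$ on $Y$. In section 3, we study the valuations fixed by $G$.

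\begin{main}
For every $R>0$ there is $n_0$ with the following property. Let $n\ge n_0$, let $Y$ be a flipped model, and let $L$ be ample on $Y$, with $m$ rational and $0<m\le R/n$. Then $(Y,\frac{3m}2B)$ is a K-polystable log Fano pair.
\end{main}

In sections 4 and 5, we estimate the difference between the stability of this pair and that of $(Y,L)$. Let $\bM$ and $\bJ$ be the non-Archimedean Mabuchi and $J$-functionals, recalled in section 2.

\begin{main}
Under the hypotheses of Theorem A, and for $n_0$ large enough, every $G$-equivariant model of $(Y,L)$ satisfies $\bM\ge\frac12n^{-24/25}\,\bJ$.
\end{main}

In section 6, we prove Theorem B and deduce our main results.

\begin{main}
For all sufficiently large $n$, every K\"ahler class on $\hil$ contains a cscK metric.
\end{main}

\begin{main}
For every $R>0$ and $n\ge n_0(R)$, every K\"ahler class $H-mB/2$ with $0<m<R/n$ on a flipped model contains a cscK metric. In particular, for large $n$ so does every K\"ahler class on the flip constructed in \cite{LQZ}.
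\end{main}

We have not computed $n_0$. Small values of $n$, and the part of the movable cone where $mn$ is unbounded, are left open.

The proof compares a gain with a loss. Invariance under $G$ gives stability a margin of at least $n^{-24/25}$. The reason is that the weights of a large tensor power fluctuate, while an invariant valuation only sees the lowest weight of each irreducible summand. Moving from $H$ to $L$ costs only $n^{-1+o(1)}$, because a point meets the other $n-1$ points in a proportion $O(nm^2)$ of its linear system.

The passage through an auxiliary log Fano pair follows \cite{Fuj,DD}. Treating one factor of $X^n$ at a time is modelled on Zhuang's product theorem \cite{Zh1}. The count in Lemma \ref{count} is that of the quantum local lemma \cite{AKS}, and Lemma \ref{disc}(i) is a form of Temkin's description of log discrepancies \cite{Tem}.

\medskip\noindent
{\bf Conventions:} We work over $\C$, and fix $R$, $Y$ and $L$ as in Theorem A. The letters $c$ and $C$ denote positive constants which depend only on $R$ and may change from line to line. We assume that $n$ is large in terms of $R$. The degree $k$ tends to infinity through sufficiently divisible integers with all other data fixed, and $o(1)$ refers to this limit from now on.

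\section{Basic facts about linear series and K-stability}

In this section, we express sections on $Y$ as polynomials on $X^n$, and write the Mabuchi functional in these terms.

Let $V=V_k=\Sym^kV_1$ be the space of polynomials of degree at most $k$ on $\C^2\subset X$. For $I\subset\{1,\dots,n\}$, let $W_I\subset V^{\otimes I}$ consist of the polynomials in the points $x_p$, $p\in I$, which vanish to order at least $km$ on every diagonal $x_p=x_q$. Put $W=W_{\{1,\dots,n\}}$. Outside codimension two, $Y$ is the quotient by $\Sn$ of the blow-up of the diagonals of $X^n$, and $B$ pulls back to twice the exceptional divisor. Hence
\begin{equation}
H^0(Y,kL)=W^{\Sn}.
\end{equation}
Similarly, vector fields on $Y$ lift to symmetric vector fields on $X^n$, so $\mathrm{Aut}_0(Y)=G$.

\begin{lemma}\label{count}
For $p\notin I$, we have $\dim W_{I\cup p}\ge(1-C/n)\dim V\cdot\dim W_I$. The same holds if the degree in one of the points is changed from $k$ to a number in $[k/2,2k]$.
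\end{lemma}

\begin{proof}
The space $W_{I\cup p}$ is the kernel of
$$V\otimes W_I\longrightarrow\bigoplus_{q\in I}\big((V\otimes V)/W_{\{p,q\}}\big)\otimes W_{I\setminus q}.$$
Filter $V\otimes V$ by the order along the diagonal. Since $\Sym^i\Omega_X$ embeds in $\OO_X^{\oplus(i+1)}$, the quotient above has dimension at most $\sum_{i<km}(i+1)\dim V_{3k}\le Cm^2(\dim V)^2$. By induction on $|I|$, we may assume $\dim W_I\ge\frac12\dim V\cdot\dim W_{I\setminus q}$. So the kernel has proportion at least $1-2Cnm^2\ge1-2CR^2/n\ge\frac12$.
\end{proof}

An \emph{invariant valuation} is a $G$-invariant divisorial valuation $v$ of $\C(X^n)$. Let $A(v)$ be its log discrepancy on $X^n$. Since $G$ is transitive on $X$, the valuation $v$ is trivial on each factor. So it is nonnegative on polynomials, and filters $V^{\otimes n}$ by $\mathrm{SL}_3$-submodules. For a space $T$ of polynomials, define the mean
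$$S_k(T,v)=\frac1{k\dim T}\int_0^\infty\dim\{f\in T\mid v(f)\ge\lambda\}\,d\lambda .$$
Write $S(T,v)$ for its limit, and put $S(v)=S(W^{\Sn},v)$. For a subgroup $\Gamma\subset\Sn$, the invariants form asymptotically a proportion $1/|\Gamma|$ of the sections of a $\Gamma$-invariant big divisor. So $S(W^\Gamma,v)$ is the mean of $\min_{\sigma\in\Gamma}\sigma v$ on $W$, and therefore
\begin{equation}\label{subgroup}
S(v)\le S(W^\Gamma,v).
\end{equation}

Every $G$-invariant divisorial valuation on $Y$ extends to an invariant valuation $v$. On a common resolution, let $h(v)$ be the value of $v$ on the pull-back of $H$ from $\Sym^n(X)$ minus its pull-back from $Y$. Both varieties have canonical class $-3H$. If a section of $aH-bB/2$ is given by the polynomial $f$, then its value $v_Y(f)$ on $Y$ and the log discrepancy on $Y$ are
\begin{equation}\label{change}
v_Y(f)=v(f)-a\,h(v)-b\,v_Y(B/2),\qquad A_Y(v)=A(v)-3h(v).
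\end{equation}

Next we recall the formalism of \cite{Li1,Li2}; see also \cite{BJ1} and \cite[\S2.3]{DD}. A \emph{model} $(\mathcal Y,\mathcal L)$ of $(Y,L)$ is a compactified test configuration on which $\mathcal L$ need not be semiample. Fix a $G$-equivariant model. We may take $\mathcal Y$ smooth and dominating $Y\times\PP^1$. Write its central fiber as $\sum\kappa_\alpha E_\alpha$, where $E_0$ is the strict transform of $Y$, and write $\mathcal L=L+\sum\kappa_\alpha t'_\alpha E_\alpha$. The valuations $\kappa_\alpha^{-1}\ord_{E_\alpha}$ restrict to distinct $G$-invariant valuations $v_\alpha$ on $Y$. Here $v_0$ is trivial, with $A(v_0)=S(v_0)=0$, and the others are divisorial. Allowing $L$ to vary among the classes $aH-bB/2$, put
$$t_\alpha=t'_\alpha-a\,h(v_\alpha)-b\,(v_\alpha)_Y(B/2).$$
By \eqref{change}, the model filters symmetric polynomials by $\min_\alpha(v_\alpha(f)+kt_\alpha)$.

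For $u=(u_\alpha)_{\alpha\ne0}$, consider the $f\in V_{ka}^{\otimes n}$ with order at least $kb$ on all diagonals and with $v(f)\ge ku_\alpha$ for all extensions $v$ of all $v_\alpha$, $\alpha\neq0$. Let $\Phi(a,b,u)$ be the limit of $k^{-2n}$ times the dimension of this space. Let $\Phi_0(a,b)$ be the same limit without the conditions from the $v_\alpha$. These are volumes on a fixed blow-up of $X^n$. So they are locally Lipschitz and homogeneous of degree $2n$. The mean of the filtration is
\begin{equation}\label{mean}
\bS(a,b,t)=t_0-\int_{-\infty}^{t_0}z(\lambda)\,d\lambda,\qquad
z(\lambda)=1-\frac{\Phi(a,b,(\lambda-t_\alpha)_\alpha)}{\Phi_0(a,b)}.
\end{equation}
We always evaluate at $(a,b)=(1,m)$. The coefficient of each prime divisor in the class defining $\Phi$ is a maximum of linear forms, and ties occur for finitely many $\lambda$. By the differentiability of volume \cite{BFJ}, $\Phi$ is thus differentiable at the points in \eqref{mean} for all but finitely many $\lambda$, and we may differentiate under the integral. Put
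$$\lmax=\sup\{\lambda\le t_0\mid z(\lambda)<1\},\qquad J(\lambda)=\int_{-\infty}^\lambda z .$$

After adding a large constant to $t$, we have $\bS=\vol(\mathcal L)/((2n+1)L^{2n})$. So $\bS$ is $C^1$, and
\begin{equation}\label{mu}
\mu_\alpha:=\partial\bS/\partial t_\alpha=\kappa_\alpha\vol_{\mathcal Y|E_\alpha}(\mathcal L)/L^{2n}
\end{equation}
is a probability vector \cite{BFJ,Li2}. Multiplication of sections shows that $\bS$ is concave in $t$. By the intersection formula of \cite{Li2}, the two functionals, normalized by $L^{2n}$, are
$$\bJ=\lmax-\bS=J(\lmax),\qquad \bM=\sum\mu_\alpha A_Y(v_\alpha)+\nabla_{K_Y}\bS,$$
where the derivative in $L$ is taken with $t'$ fixed. Define
$$\bA=\sum\mu_\alpha A(v_\alpha),\qquad \bD=\sum\mu_\alpha\big(t_\alpha+S(v_\alpha)-\bS\big).$$
Every bracket in $\bD$ is nonnegative, since the filtration is at most $v_\alpha+kt_\alpha$. By \eqref{change}, we have $\bM=\bA-3\,\partial_a\bS$, now with $t$ fixed. Since $\bS$ is homogeneous of degree one in $(a,b,t)$, Euler's identity gives
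\begin{equation}\label{M}
\tfrac13\bM=\sum\mu_\alpha\big(\tfrac13A(v_\alpha)-S(v_\alpha)\big)+\bD+m\,\partial_b\bS .
\end{equation}
Sections 3, 4 and 5 deal with these three terms in turn.

\section{Invariant valuations}

Our aim in this section is the inequality $3S(v)\le(1-n^{-24/25})A(v)$. We fix an invariant valuation $v$, scaled to have integer values, and write $A=A(v)$.

Adjoin a variable $\pi$, take the Gauss extension of $v$ with $v(\pi)=1$, and extend it to an algebraic closure. For $P\subset\{1,\dots,n\}$, let $K_P$ be the strict henselization of $\C(x_P,\pi)$ in this closure. Its valuation ring $O=O_P$ has uniformizer $\pi$ and algebraically closed residue field. For $Q$ disjoint from $P$, the values of $v$ on $K_P(x_Q)$ are still integers. Let $A(P)$ be the log discrepancy of the restriction of $v$ to $X^P$, and put
$$a(Q|P)=A(P\cup Q)-A(P).$$
Note that $a(p|\emptyset)=0$. For $p\notin P$, define two modules of affine-linear functions:
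$$\Lambda_0=V_1\otimes O\ \subset\ \Lambda_p=\{\ell\in V_1\otimes K_P\mid v(\ell(x_p))\ge0\}.$$
The function $1$ is primitive in both. For a lattice $\Lambda$ between them, put $|\Lambda|=\length(\Lambda/\Lambda_0)$. Such a lattice has a basis $1,z_1,z_2$, and we call $z_1(x_p),z_2(x_p)$ its coordinates.

\begin{lemma}\label{disc}
{\rm(i)} The number $a(Q|P)$ is the maximum of $\sum v(f_i)-v(\Jac(f))$ over all $f_1,\dots,f_{2|Q|}\in K_P(x_Q)$ with nonzero Jacobian in $x_Q$. In particular, it increases with $P$.

{\rm(ii)} Choose lattices $\Lambda_0\subset\Lambda'_p\subset\Lambda_p$ for $p\in Q$, with coordinates $z$. Then $\eta=a(Q|P)-\sum|\Lambda'_p|$ is nonnegative. If $f\in O[z]$ has nonzero reduction $\bar f$, of multiplicity $j$ along the center of $v$ in the special fiber, then $v(f)\le j\eta$.

{\rm(iii)} Every nonzero $f\in V^{\otimes n}$ has $v(f)\le kA$.
\end{lemma}

\begin{proof}
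(i) In a divisorially valued field, the forms $d\log f$ span a lattice of differentials. A basis comes from a uniformizer and lifts of a transcendence basis of the residue field. The log discrepancy is the order of the coordinate volume form in the determinant of this lattice. This order is unchanged by adjoining $\pi$ (and a factor $d\log\pi$), and by unramified extensions. A basis for $\C(x_P,\pi)$ extends to one for $\C(x_{P\cup Q},\pi)$. So $a(Q|P)$ is the order of $dx_Q$ in the determinant of the relative lattice. Now $\bigwedge d\log f_i=(\Jac(f)/\prod f_i)\,dx_Q$ has nonnegative order, and has order zero for a basis.

(ii) Since $v(\Jac(z))=-\sum|\Lambda'_p|$ and $v(z_i)\ge0$, (i) gives $\eta\ge0$. Replacing $z_i$ by $f$ in this tuple gives $v(\partial f/\partial z_i)\ge v(f)-\eta$. Some derivative of $f$ of order $j$ has value zero.

(iii) For a subset $P$, let $v_P(f)$ be the least value of $v$ on the coefficients of $f$, regarded as a polynomial in the points outside $P$. This is a valuation, trivial for $P=\emptyset$ and equal to $v$ for the full set. By (ii) with $\Lambda'_p=\Lambda_0$, we have $v_{P\cup p}(f)\le v_P(f)+k\,a(p|P)$. Add these inequalities along a chain of subsets.
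\end{proof}

By (ii), $\Lambda_p$ is itself a lattice. We put
$$\eta(Q|P)=a(Q|P)-\sum_{p\in Q}|\Lambda_p|,\qquad
d(p,q|P)=\length\frac{\Lambda_p+\Lambda_q}{\Lambda_p\cap\Lambda_q}.$$
Given the points in $P$, the first number measures how far $v$ is from being defined by linear conditions on each point of $Q$. The second compares the linear conditions on $x_p$ and $x_q$. For a space $T$ of polynomials in $x_Q$, put
$$s(T|P)=\frac1{k\dim T}\length\big(\{f\in T\otimes K_P\mid v(f)\ge0\}/(T\otimes O)\big).$$

\begin{lemma}\label{chain}
Let $U$ be a space of polynomials in the points outside $Q$, and let $W'\subset T\otimes U$. Then
$$S_k(W',v_{P\cup Q})-S_k(W',v_P)\le\frac{\dim T\cdot\dim U}{\dim W'}\,s(T|P).$$
\end{lemma}

\begin{proof}
We have $v_{P\cup Q}\ge v_P$, and the same holds for the induced filtrations on $(T\otimes U)/W'$. Sums of jumping numbers are additive in exact sequences, so we may assume $W'=T\otimes U$.

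Choose an $O$-basis $e_i$ of $T\otimes O$ such that the $\pi^{-w_i}e_i$ form a basis of $\{v\ge0\}$. Write $f\in T\otimes U$ as $\sum f_ie_i$, where the $f_i$ lie in the field $K'$ generated over $K_P$ by the points outside $P\cup Q$. Then $v_P(f)=\min v_P(f_i)$ and $v_{P\cup Q}(f)=\min(v_P(f_i)+w_i)$.

Filter the space $\{v_{P\cup Q}\ge\lambda\}$ by $v_P$. Its $j$-th graded piece lies in $T\otimes\mathrm{gr}^jU$. Over the residue field of $K'$, it also lies in the span of those $\bar e_i$ with $w_i\ge\lambda-j$. If there are $r$ such indices, some coordinate projection $T\to\C^r$ is injective on this span. So the graded piece has dimension at most $r\dim\mathrm{gr}^jU$. Summing over $j$ and over the integers $\lambda\ge1$ gives the bound $\sum_{i,j}(w_i+j)\dim\mathrm{gr}^jU$, which is the assertion.
\end{proof}

\begin{lemma}\label{step}
Regard $V$ as a space of polynomials in $x_p$, and $\Sym^2V$ as the symmetric polynomials in $x_p,x_q$. Then

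{\rm(i)} $3s(V|P)\le a(p|P)-\frac12\eta(p|P)+o(1)$;

{\rm(ii)} $3s(\Sym^2V|P)\le a(\{p,q\}|P)-c\,d(p,q|P)+6\,\eta(\{p,q\}|P)+o(1)$.
\end{lemma}

\begin{proof}
(i) The lattice $\Sym^k\Lambda_p$ has length $\frac13k|\Lambda_p|\dim V$ over $V\otimes O$. In the coordinates of $\Lambda_p$, the center of $v$ lies on no line, for otherwise $\Lambda_p$ could be enlarged. The residue field is algebraically closed, so the center is the whole plane or a curve of degree at least two. For any basis of $\Sym^k\Lambda_p$, the multiplicities of the reductions along the center therefore add up to at most
$$\sum_{j\ge1}\dim V_{k-2j}=\big(\tfrac16+o(1)\big)k\dim V.$$
By Lemma \ref{disc}(ii), $s(V|P)\le\frac13|\Lambda_p|+\frac16\eta(p|P)+o(1)$.

(ii) Let $M$ be the lattice of symmetric tensors in $\Sym^k\Lambda_p\otimes\Sym^k\Lambda_q$. By Lemma \ref{disc}(ii), the lattice $\{v\ge0\}$ lies in $\pi^{-2k\eta}M$, where $\eta=\eta(\{p,q\}|P)$. Choose a basis $\ell_i$ of $\Lambda_q$ such that the $\pi^{-\zeta_i}\ell_i$ form a basis of $\Lambda_p$. Then $M$ has the basis
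$$\pi^{-\min(\zeta\cdot\beta,\ \zeta\cdot\beta')}\big(\ell^\beta\otimes\ell^{\beta'}+\ell^{\beta'}\otimes\ell^\beta\big).$$
So its length over $\Sym^2V\otimes O$, divided by $k\dim\Sym^2V$, tends to
$$\tfrac13(|\Lambda_p|+|\Lambda_q|)-\tfrac12\mathbb E\,|\zeta\cdot(\beta-\beta')|,$$
where $\beta,\beta'$ are now independent uniform points of the standard simplex. This expectation is at least $c(\max\zeta_i-\min\zeta_i)$. As $1$ is primitive in both lattices, $\min\zeta_i\le0\le\max\zeta_i$. Thus $d(p,q|P)=\sum|\zeta_i|\le3(\max\zeta_i-\min\zeta_i)$.
\end{proof}

By Lemma \ref{count}, the ratio of dimensions in Lemma \ref{chain} is at most $1+C/n$ when $W'=W$, $T=V$, and $U=W_I$ with $I$ the set of all other points. Adding the points one at a time, we get for every $Q$
\begin{equation}\label{tele}
3S(W,v)\le3S(W,v_Q)+(1+C/n)\big(A-A(Q)\big).
\end{equation}
The next two lemmas use the invariance of $v$ to improve on this.

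\begin{lemma}\label{last}
Let $P$ be the complement of $p$, and $a=a(p|P)$. Then
$$A-3S(v)\ge a^2/(50A)-CA/n.$$
\end{lemma}

\begin{proof}
Put $\varepsilon=a/(16A)\le1/16$. Define $W_\pm$ like $W$, but with degree $(1\pm\varepsilon)k$ in $x_p$. The dimension of the subspace $\{v\ge\lambda\}$ is a convex function of the degree in $x_p$. Indeed, its successive differences count leading forms in $x_p$, and multiplication by a coordinate of $x_p$ embeds each space of leading forms in the next. By Lemma \ref{count}, it follows that
$$2S(W,v)\le(1+C/n)\big((1+\varepsilon)^2S(W_+,v)+(1-\varepsilon)^2S(W_-,v)\big).$$
Apply Lemmas \ref{chain} and \ref{step}(i) to $W_+$ with $p$ as the first point. Since $a(p|\emptyset)=0$, we get $3S(W_+,v)\le(1+C/n)A$. Apply them to $W_-$ with $p$ as the last point to get $3S(W_-,v)\le(1+C/n)(A-\varepsilon a)$. Finally,
$$(1+\varepsilon^2)A-\tfrac12(1-\varepsilon)^2\varepsilon a\le A-a^2/(50A),$$
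and $S(v)\le S(W,v)$ by \eqref{subgroup}.
\end{proof}

\begin{lemma}\label{block}
Let $Q$ be disjoint from $P$, with $3\le r=|Q|\le\sqrt n$. Put $\Lambda=\bigcap_{p\in Q}\Lambda_p$ and $\eta^*=a(Q|P)-r|\Lambda|$. Then
$$A-3S(v)\ge(c\sqrt r-C)|\Lambda|-Cr\eta^*-CA/n.$$
\end{lemma}

\begin{proof}
We first show that $A(Q)\ge(r-2)|\Lambda|$. Among all coordinates of all differences of points of $Q$, choose one of least value, say the coordinate $x'_q-x'_p$ of $x_q-x_p$. For any other $i\in Q$, put
$$f_1=x'_i-x'_p,\qquad f_2=\det(x_q-x_p,\ x_i-x_p).$$
Writing the determinant in the coordinates of $\Lambda$ shows $v(f_2)\ge|\Lambda|$. The Jacobian of $f_1,f_2$ in $x_i$ is $\pm(x'_q-x'_p)$, whose value is at most $v(f_1)$. So $a(i|\{p,q\})\ge|\Lambda|$ by Lemma \ref{disc}(i), and monotonicity gives the claim.

Next we bound $S(V^{\otimes Q},v)$. Choose an $O$-basis $\ell_i$ of $\Lambda_0$ such that the $\pi^{-\xi_i}\ell_i$ form a basis of $\Lambda$. Then $\min\xi_i=0$ and $\sum\xi_i=|\Lambda|$. Give $\ell_i$ the weight $\xi_i$. Split the filtration of $V^{\otimes Q}$ by $v$ into irreducible $\mathrm{SL}_3$-modules $Z$. On each of them $v$ takes a constant value $v(Z)$.

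The module $Z\otimes O$ is stable under $\mathrm{GL}_3(O)$. So it contains a primitive vector $f$ which is homogeneous in the $\ell_i$ of the lowest weight $w_Z$ occurring in $Z$. Then $\pi^{-w_Z}f$ has nonzero reduction in the coordinates of $\Lambda$, of degree at most $rk$. By Lemma \ref{disc}(ii),
$$v(Z)\le v(f)\le w_Z+rk\,\eta^*.$$
The weights of every $Z$ have the same mean $\bar w=rk|\Lambda|/3$, and $\bar w-w_Z$ is at least half of their mean absolute deviation. Averaged over $Z$, this deviation is that of a sum of $r$ independent copies of the weight of $V$. Comparing second and fourth moments shows that it is at least $ck\sqrt r\,|\Lambda|$. Hence
$$3S(V^{\otimes Q},v)\le(r-c\sqrt r)|\Lambda|+3r\eta^*.$$
By Lemma \ref{count}, $W$ has proportion at least $1-Cr/n$ in $V^{\otimes Q}\otimes W_{Q^c}$. So $S(W,v_Q)\le(1+Cr/n)S(V^{\otimes Q},v)$. Now use \eqref{tele}, \eqref{subgroup} and $r^2\le n$.
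\end{proof}

\begin{theorem}\label{gap}
Put $\gamma=n^{-24/25}$. Every invariant valuation satisfies $3S(v)\le(1-\gamma)A(v)$.
\end{theorem}

\begin{proof}
Suppose that $A-3S(v)<\gamma A$. Take a uniformly random ordering $p_1,\dots,p_n$ of the points, and put $P_j=\{p_1,\dots,p_j\}$. Define
$$a_j=\mathbb E\,a(p_{j+1}|P_j),\qquad\eta_j=\mathbb E\,\eta(p_{j+1}|P_j),\qquad d_j=\mathbb E\,d(p_{j+1},p_{j+2}|P_j).$$
The $a_j$ are nonnegative and increasing, with sum $A$. We claim that
\begin{equation}\label{small}
a_{n-1}\le C\sqrt\gamma A,\qquad\sum_j\eta_j\le C\gamma A,\qquad\sum_{j\text{ even}}d_j\le C\sqrt\gamma A.
\end{equation}
The first bound follows from Lemma \ref{last}. Lemmas \ref{chain} and \ref{step}(i) give $3S(v)\le(1+C/n)(A-\frac12\sum\eta_j)$, whence the second.

For the third, let $\Gamma$ be generated by the transpositions $(p_1p_2),(p_3p_4),\dots$. Apply Lemma \ref{chain} to $W^\Gamma$, adding the points in pairs, with a single last point if $n$ is odd. For a pair $Q$ we take $T=\Sym^2V$ and $U=(W_{Q^c})^\Gamma$. The ratio of dimensions is again at most $1+C/n$. By \eqref{subgroup} and Lemma \ref{step},
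$$3S(v)\le(1+C/n)\Big(A-c\sum_{j\text{ even}}d_j+6\sum_{j\text{ even}}(2\eta_j+a_{j+1}-a_j)\Big),$$
since $2\eta_j+a_{j+1}-a_j$ is the expectation of $\eta(\{p_{j+1},p_{j+2}\}|P_j)$. This proves \eqref{small}.

Let $r=\lfloor n^{1/10}\rfloor$. For even $j\le n-r$, apply Lemma \ref{block} to $P=P_j$ and $Q=\{p_{j+1},\dots,p_{j+r}\}$. Since $|\Lambda_p|-|\Lambda|\le\sum_{q\in Q}d(p,q|P)$, we have
$$\mathbb E\,\eta^*\le\sum_{i<r}(a_{j+i}-a_j)+r\eta_j+r^2d_j,\qquad \mathbb E\,|\Lambda|\ge a_j-\mathbb E\,\eta^*/r.$$
Sum over these $j$. The sum of the $a_j$ is at least $\frac12(A-(r+1)a_{n-1})$, and $r\sqrt\gamma$ is small. So \eqref{small} yields $\sum_j\mathbb E\,\eta^*\le Cr^2\sqrt\gamma A$ and $\sum_j\mathbb E\,|\Lambda|\ge A/4$. Lemma \ref{block} now gives
$$n\gamma\ge c\sqrt r-Cr^3\sqrt\gamma-C.$$
But $n\gamma=n^{1/25}$, while $\sqrt r\sim n^{1/20}$ and $r^3\sqrt\gamma\le1$. This is impossible for large $n$.
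\end{proof}

\begin{proof}[Proof of Theorem A]
We have $-K_Y-\frac{3m}2B=3L$. Let $v$ be a $G$-invariant divisorial valuation on $Y$. By \eqref{change}, its log discrepancy for the pair exceeds its mean order of vanishing on $3L$ by $A(v)-3S(v)>0$. Applying this on an equivariant log resolution shows that the pair is klt. Since $G$ is reductive, the strict inequality for all $G$-invariant divisors implies K-polystability by \cite[Corollary 4.14]{Zh2}.
\end{proof}

\section{The lower tail of the filtration}

We return to the model fixed in section 2. The errors in section 5 will be $O(1/n)$ for each $\lambda$, so we must restrict the range of $\lambda$. In this section, we show that the term $\bD$ pays for the part which is cut off.

By Lemma \ref{disc}(iii), $\lmax\le t_\alpha+A(v_\alpha)$ for all $\alpha$. By concavity in $t$, we have $\bS-\sum\mu_\alpha t_\alpha\ge\bS(1,m,0)=0$. Therefore
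\begin{equation}\label{JA}
\bJ=\lmax-\bS\le\bA,\qquad \bS-\sum\mu_\alpha t_\alpha\le\bA.
\end{equation}

\begin{lemma}\label{tail}
If $\lambda<\lmax$ and $0<z(\lambda)<1/e$, then
$$J(\lambda)\,\log\frac1{e\,z(\lambda)}\le\bD+z(\lambda)(\lmax-\lambda).$$
\end{lemma}

\begin{proof}
For $u=(u_\alpha)_{\alpha\ne0}$, let $-\mathcal J(u)$ be the value of $\bS$ at $t_0=0$, $t_\alpha=-u_\alpha$. The function $\mathcal J$ is $C^1$, convex and increasing. Put $\nu_\alpha=\partial\mathcal J/\partial u_\alpha$. By \eqref{mean},
$$\sum\nu_\alpha(u)=1-\Phi(1,m,u)/\Phi_0 .$$
By \eqref{mu}, $\nu_\alpha$ is a constant multiple of a restricted volume along $E_\alpha$. So it is nonincreasing in each $u_\beta$ with $\beta\ne\alpha$, and it is log-concave \cite{ELMNP}.

Now fix $u_\alpha=\lambda-t_\alpha$. Then $\mathcal J(u)=J(\lambda)$ and $\sum\nu_\alpha(u)=z(\lambda)$. Also $\nu_\alpha(u)\le\mu_\alpha$, because up to a translation we have only lowered $t_0$ to $\lambda$. By convexity and monotonicity, lowering the coordinates with $\nu_\alpha(u)=0$ changes neither $\mathcal J$ nor its gradient. We make them negative, so that they impose no condition, and discard them. Thus all $\nu_\alpha(u)>0$.

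Put $\varrho=1/(e\,z(\lambda))>1$. Consider the closed set of all $u'\ge u$ with $\nu_\alpha(u')\le\varrho\,\nu_\alpha(u)$ for every $\alpha$. For such $u'$, the conditions $v_\alpha\ge ku'_\alpha$ remove a proportion at most $1/e$ of the sections. The limiting distribution of $v_\alpha$ on $H^0(Y,kL)$ is that of an affine function on an Okounkov body \cite{LM}. By Gr\"unbaum's inequality \cite{Gru}, more than $1/e$ of its mass lies below its mean. Hence $u'_\alpha\le S(v_\alpha)$, and our set is compact.

Let $u'=u+w$ maximize $\sum u'_\alpha$ on this set. Then $\nu_\alpha(u')=\varrho\,\nu_\alpha(u)$ for all $\alpha$, since otherwise $u'_\alpha$ could be increased. By monotonicity, this forces $w_\alpha>0$. Log-concavity gives $\nu_\alpha(u-sw)\le\varrho^{-s}\nu_\alpha(u)$ for $s\ge0$. So
$$J(\lambda)=\int_0^\infty\sum w_\alpha\nu_\alpha(u-sw)\,ds\le\frac1{\log\varrho}\sum\nu_\alpha(u)\big(S(v_\alpha)+t_\alpha-\lambda\big).$$
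The last sum is at most $\bD+z(\lambda)(\bS-\lambda)$.
\end{proof}

\begin{proposition}\label{cut}
For $N\ge1$, we have $J\big(\lmax-e^{N+1}n^{1/N}\bA\big)\le\bD/N+\bA/n$.
\end{proposition}

\begin{proof}
By \eqref{JA}, we may assume $\bA>0$. Put $j(s)=J(\lmax-s)\le\bA$ and $s_0=e^{N+1}\bA$. Since $s\,z(\lmax-s)\le\bJ\le\bA$, we have $z(\lmax-s)\le e^{-N-1}$ for $s\ge s_0$. In this range, Lemma \ref{tail} gives $Nj(s)\le\bD-sj'(s)$. So $s^N(j(s)-\bD/N)$ is nonincreasing. Compare its values at $s_0$ and $n^{1/N}s_0$.
\end{proof}

\section{Restriction to the divisor $B$}

The last term of \eqref{M} compares the filtration with its restriction to $B$. In this section, we bound this restriction by what happens when two of the $n$ points are fixed, and show that two points account for only $O(1/n)$ of the total. Fix $\rho\ge0$, and put $\lambda_*=\lmax-\rho$.

For $\lambda<\lmax$, let $F^\lambda\subset W$ be the subspace counted by $\Phi$ in \eqref{mean}. It is stable under $\mathrm{SL}_3\times\Sn$. Put $U=W_{\{3,\dots,n\}}$. By Lemma \ref{count}, the limiting proportion $\theta$ of $W$ in $V\otimes V\otimes U$ is at least $1-C/n$.

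Choose very general affine coordinates on each factor of $X^n$. Assign to a polynomial its lexicographically least exponent, reading the exponents of $x_1$ and $x_2$ first. Let $\Delta$ be the standard triangle. The Okounkov body $\mathcal P(\lambda)$ of $F^\lambda$ lies in $\Delta\times\Delta\times\mathcal P_U$, where $\mathcal P_U$ is the body of $U$. We use three standard facts.
\begin{itemize}
\item The bodies $\mathcal P(\lambda)$ are the slices of a convex set in the space with the extra coordinate $\lambda$.
\item For large $k$, every lattice point in $k$ times a compact subset of the interior of $\mathcal P(\lambda)$ is an exponent of $F^\lambda$ \cite{KK,LM}.
\item Generic initial subspaces are Borel-fixed \cite[\S15.9]{Eis}. So in each of the first two factors, the exponents are stable under $(i,j)\mapsto(i-1,j+1)$ and $(i,j)\mapsto(i,j-1)$, whenever the result is nonnegative.
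\end{itemize}

Give $\Delta$, its edge $\{i=0\}$, and $\mathcal P_U$ their uniform probability measures. For $y\in\mathcal P_U$, let $\varphi(\lambda,y)$ be the measure of the fiber $\mathcal P(\lambda,y)\subset\Delta\times\Delta$. For $p=1,2$, let $\varphi_p(\lambda,y)$ be the measure of its trace on the face where the $p$-th factor lies on that edge. A bar denotes the average over $y$, so that $\bar\varphi=\theta(1-z)$. Let $r(\lambda)$ be the measure of the set of $y$ with $\mathcal P(\lambda,y)\ne\emptyset$.

Put $\tau=-m\,\partial_b\Phi_0/\Phi_0$ and $g(\lambda)=\partial_b\Phi/\partial_b\Phi_0$. Differentiating \eqref{mean} gives
\begin{equation}\label{db}
-m\,\partial_b\bS=\tau\int_{-\infty}^{\lmax}\big(g(\lambda)-1+z(\lambda)\big)\,d\lambda .
\end{equation}

\begin{lemma}\label{onB}
We have $0<\tau\le C$ and $g(\lambda)\le\min\{1,\ r(\lambda)+C/n\}$.
\end{lemma}

\begin{proof}
Let $E$ be the exceptional divisor of the blow-up of $X^2$ along the diagonal, and put $\mathcal M_j=\OO(k,k)(-jE)|_E$. As $E$ is the flag variety, for $0\le j\le k$ we have
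$$h^0(\mathcal M_j)=\tfrac12(2k-2j+1)(j+1)(2k-j+2).$$
Put $\Theta=\binom n2\lim k^{1-2n}\,h^0(\mathcal M_{km})\dim U$. We shall prove that
\begin{equation}\label{Theta}
-\partial_b\Phi\le r(\lambda)\,\Theta,\qquad -\partial_b\Phi_0\ge(1-C/n)\,\Theta.
\end{equation}
This gives $\tau>0$ and $g\le r+C/n$. For $\lambda\ll0$, the first inequality gives $\tau\le m\Theta/\Phi_0\le Cn^2m^2\le C$. Also $g\le1$, since $\dim(W/F^\lambda)$ can only drop when the order along the diagonals is raised.

Regard $F^\lambda$ as a space of $U$-valued sections on $X^2$. The rank $r_k$ of the sheaf which they generate is the number of exponents of the form $(0,0,y)$. So $r_k\le(r(\lambda)+o(1))\dim U$. The sections of order at least $j$ on $x_1=x_2$ restrict to a subspace of $H^0(\mathcal M_j)\otimes U$ whose generic rank on $E$ is at most $r_k$. A general projection $U\to\C^{r_k}$ is injective on this subspace, which thus has dimension at most $r_k\,h^0(\mathcal M_j)$. Summing over the diagonals and over $km\le j<k(m+\varepsilon)$, and letting $\varepsilon\to0$, proves the first inequality in \eqref{Theta}.

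For the second, let $\widetilde B$ be the normalization of $B\subset Y$ in the function field of $E\times X^{n-2}$. It has degree $(n-2)!$ over $B$. Since $L$ is ample, $\Phi_0=n!\,L^{2n}/(2n)!$, and so
$$-\partial_b\Phi_0=\binom n2\lim k^{1-2n}\,h^0(\widetilde B,kL).$$

\medskip\noindent
{\bf Claim.} {\it Let $f\in H^0(\mathcal M_{km})\otimes U$ vanish to order at least $2km$ on the locus $x_q=x_1$ of $E\times X^{n-2}$, for every $q\ge3$. Then $f$ is a regular section of $kL$ on $\widetilde B$.}

\medskip
It suffices to check this in codimension one. The map $Y\dashrightarrow\hil$ is an isomorphism outside codimension three in $Y$. Indeed, log discrepancies increase strictly over a flipped locus \cite[Lemma 3.38]{KM}. Blowing up a component of codimension two would give a divisor which is exceptional over the smooth variety $\hil$ and has log discrepancy less than $2$.

By \cite{Bri}, we thus need only consider subschemes with one double point, two double points, or one curvilinear triple point. Near these, ordering the points gives a smooth cover, on which the points of a cluster are $(s_p,\phi(s_p))$ for a variable polynomial $\phi$. The ideal of $x_p=x_q$ becomes $(s_p-s_q)$, the class $B/2$ pulls back to the sum of the divisors $s_p=s_q$, and $\widetilde B$ is given by $s_1=s_2$. So $f$ must vanish to order $km$ on $s_p=s_q$ for $p,q\ge3$, and to order $2km$ on $s_q=s_1$. Both conditions hold, which proves the Claim.

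As in Lemma \ref{count}, each $q$ imposes at most
$$\sum_{i<2km}(i+1)\,h^0\big(\mathcal M_{km}\otimes\OO_X(k)\big)\dim W_{\{4,\dots,n\}}\le Cm^2\,h^0(\mathcal M_{km})\dim U$$
conditions. Since $nm^2\le C/n$, the second inequality in \eqref{Theta} follows.
\end{proof}

\begin{lemma}\label{euler}
For $p=1,2$, we have $\int_{\lambda_*}^{\lmax}(\bar\varphi_p-\bar\varphi)\,d\lambda\le C(\rho+\bA)/n$.
\end{lemma}

\begin{proof}
Let $N_k$ be the dimension of the restriction of $F^\lambda$ to the locus where one point lies on a line. By symmetry, it depends on neither the point nor the line. Polynomials with distinct exponents on the $p$-th face have independent restrictions, and the move $(i,j)\mapsto(0,i+j)$ maps the interior of $\mathcal P(\lambda)$ onto the interior of its trace on that face. So
$$N_k\ge(\bar\varphi_p+o(1))\,k\dim V\cdot\dim U.$$
As in Lemma \ref{last}, raising the degree in any point by one adds at least $N_k$ dimensions, and this persists in higher degrees. Since $\dim V\sim k^2/2$, we get $\theta\,\partial_a\Phi/\Phi_0\ge2n\bar\varphi_p$.

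Put $\psi_\alpha(\lambda)=-(\partial\Phi/\partial u_\alpha)/\Phi_0$, which is nonnegative and vanishes for $\lambda<t_\alpha$. Put $\psi=\sum_{\alpha\ne0}(\lambda-t_\alpha)\psi_\alpha\ge0$. Euler's identity for $\Phi$ reads
$$\partial_a\Phi/\Phi_0=2n(1-z)+\tau g+\psi.$$
By Lemma \ref{onB}, $2n(\bar\varphi_p-\bar\varphi)\le C+\psi$. Now $\int^{\lmax}_{-\infty}\psi_\alpha=\mu_\alpha$ by \eqref{mean}, and $\sum\psi_\alpha=z'$. The remaining mass $\mu_0$ of the distribution is an atom at $t_0$. Hence $\int^{\lmax}_{-\infty}\psi=\bS-\sum\mu_\alpha t_\alpha$, which is at most $\bA$ by \eqref{JA}.
\end{proof}

\begin{lemma}\label{slices}
We have
$$\int_{\lambda_*}^{\lmax}(r-\bar\varphi)\,d\lambda\le C\int_{\lambda_*}^{\lmax}(\bar\varphi_1+\bar\varphi_2-2\bar\varphi)\,d\lambda+CJ(\lambda_*)+C\rho/n.$$
\end{lemma}

\begin{proof}
Consider a Borel-stable subset of $\Delta$ of measure $\omega$, whose trace on the edge has length $s$. It lies in $\{i+j\le s\}$. So $s\ge\sqrt\omega$, and $s-\omega\ge\frac12\omega(1-\omega)$. The variance of a function of two independent variables is at most the sum of its mean conditional variances. Applying this to the indicator function of $\mathcal P(\lambda,y)$ gives
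\begin{equation}\label{iso}
\varphi_1+\varphi_2-2\varphi\ge\tfrac12\varphi(1-\varphi).
\end{equation}

Let $w(y)$ be the value of $\varphi(\lambda,y)$ for $\lambda\ll0$. Then $\bar w=\theta$. So the $y$ with $w(y)<3/4$ have measure at most $C/n$, and contribute at most $C\rho/n$. Fix any other $y$. Let $\lambda_2$ be the supremum of the $\lambda<\lmax$ with nonempty fiber, and $\lambda_1$ the supremum of those with $\varphi\ge1/2$. We may assume $\lambda_2>\lambda_*$.

Below $\lambda_1$, we have $1-\varphi\le2\varphi(1-\varphi)$. By the Brunn--Minkowski inequality, $\varphi^{1/4}$ is concave in $\lambda<\lambda_2$. So $1/32\le\varphi\le1/2$ on the lower half of $(\lambda_1,\lambda_2)$. There both $\varphi(1-\varphi)\ge1/64$ and $w-\varphi\ge1/4$. We use the first bound above $\lambda_*$ and the second below it to estimate $\lambda_2-\lambda_1$. This gives
$$\int_{\lambda_*}^{\lambda_2}(1-\varphi)\,d\lambda\le130\int_{\lambda_*}^{\lmax}\varphi(1-\varphi)\,d\lambda+8\int_{-\infty}^{\lambda_*}(w-\varphi)\,d\lambda.$$
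Average over $y$, and use \eqref{iso} and $\bar w-\bar\varphi=\theta z$.
\end{proof}

\begin{proposition}\label{loss}
For every $\rho\ge0$, we have $-m\,\partial_b\bS\le C\big(J(\lmax-\rho)+(\rho+\bA)/n\big)$.
\end{proposition}

\begin{proof}
By Lemma \ref{onB}, the integrand in \eqref{db} is at most $z$ below $\lambda_*$, and at most $r-\bar\varphi+C/n$ above $\lambda_*$. Apply Lemmas \ref{slices} and \ref{euler}.
\end{proof}

\section{Existence of the metrics}

We now combine the three estimates and pass from stability to metrics.

\begin{proof}[Proof of Theorem B]
Let $C_1$ be the constant of Proposition \ref{loss}, and put $N=\max(C_1,50)$. Take $\rho=e^{N+1}n^{1/N}\bA$. By \eqref{M}, Theorem \ref{gap}, and Propositions \ref{cut} and \ref{loss},
$$\tfrac13\bM\ge\tfrac13n^{-24/25}\bA+\bD-C_1\big(\bD/N+3e^{N+1}n^{-49/50}\bA\big).$$
The coefficient of $\bD$ is nonnegative, and $N$ depends only on $R$. So $\bM\ge\frac12n^{-24/25}\bA$ for large $n$. Finally, $\bA\ge\bJ$ by \eqref{JA}.
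\end{proof}

We use the following theorem of Chi Li \cite{Li1}, which rests on the estimates of Chen and Cheng \cite{CC}. We state it for a group with trivial center, so that no twisting of $\bJ$ is needed.

\begin{theorem}\label{Li}
Let $(Y,L)$ be a polarized manifold such that $G=\mathrm{Aut}_0(Y)$ is reductive with trivial center. Suppose that $\bM\ge\delta\bJ$ for some $\delta>0$ and all $G$-equivariant models. Then $c_1(L)$ contains a cscK metric.
\end{theorem}

\begin{proof}[Proof of Theorems C and D]
For rational $m$, the first assertion of Theorem D follows from Theorem B and Theorem \ref{Li}.

For irrational $m$, we use that $\delta=\frac12n^{-24/25}$ is independent of $m$. In this paragraph and the next, $I$ and $J$ are Aubin's functionals. Let $\sigma(m)$ be the supremum of the $\sigma$ such that the Mabuchi energy minus $\sigma(I-J)$ is bounded below on the $\mathrm{PU}(3)$-invariant potentials of finite energy in the class \eqref{L}. If $\sigma(m)>0$, the class contains a cscK metric, by the invariant form of the theorem of \cite{CC} used in \cite{Li1}. By \cite[\S5]{BJ2}, the twisted coercivity threshold of any functional on measures of finite energy is continuous in the K\"ahler class. Applied to the functional which is the entropy on invariant measures and $+\infty$ elsewhere, this shows that $\sigma(m)$ is continuous. So it suffices to prove $\sigma(m)\ge\delta/(2n)$ for rational $m$.

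Since $I-J\le2nJ$, we need the Mabuchi energy minus $\delta'J$ to be bounded below for each $\delta'\in(0,\delta)$. If it is not, the compactness argument of \cite{BBJ} gives an invariant geodesic ray along which $J$ has slope $1$ and the Mabuchi energy has slope at most $\delta'$. Three results of \cite{Li1} apply to such a ray. It is maximal, and so comes from a $G$-invariant non-Archimedean metric of finite energy. This metric has $\bJ=1$ and $\bM\le\delta'$. Finally, it is a limit of $G$-equivariant models along which $\bM$ and $\bJ$ converge. This contradicts Theorem B.

It remains to locate the two K\"ahler cones. On $\hil$, every K\"ahler class is a multiple of \eqref{L} with $0<m<1/(n-1)$. The flip of \cite{LQZ} modifies only the locus of collinear subschemes. Let $n-1$ points move in a pencil on a line, and fix the last point off the line. This curve misses that locus, and $L$ has degree $1-(n-2)m$ on it. So the K\"ahler classes on the flip have $1/(n-1)<m<1/(n-2)$. Both cones are covered by $R=2$.
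\end{proof}

\end{document}
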